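\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Precise Error Rates for Polynomial Threshold Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

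\begin{document}
\maketitle

\begin{abstract}
Moitra and Wein showed, under a strengthened low-degree conjecture, that linear spectral statistics have the best tradeoff between type I and type II errors among efficient tests for the $n\times n$ spiked Wigner model below the spectral threshold. We prove this optimality with no conjecture for tests that threshold a polynomial. The result covers every polynomial of degree at most $n^{1/2-\epsilon}$. It also covers degree up to $n^{1-\epsilon}$, which is essentially optimal, provided the sign of the polynomial is determined by $n^{o(1)}$ digits of precision.

The main ingredient is that a degree-$D$ polynomial threshold function on Gaussian space has sandwiching polynomials of degree $D^{2+o(1)}$, in any dimension. The exponent is optimal, and earlier dimension-free bounds were at least doubly exponential in $D$. As a consequence, for any alternative against a Gaussian null, a bound on the low-degree likelihood ratio implies a lower bound against polynomial threshold tests, with only a polynomial loss in degree.
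\end{abstract}

\tableofcontents

\section{Introduction}

The Neyman--Pearson lemma identifies the best test between two simple hypotheses: threshold the likelihood ratio. In high dimensions this test may take exponential time, and a low-degree polynomial is often used as a model of what can be computed in its place. The usual low-degree lower bounds, however, concern only the means and variances of polynomials. They do not say how often the test ``reject when $p(Y)>0$'' is wrong. This paper determines the optimal error rates for such tests.

\subsection{Spiked Wigner model}

Our main example is the problem studied by Moitra and Wein~\cite{MW25}.

\begin{definition}[Spiked Wigner testing problem]\label{def:wigner}
Fix $\lambda\ge0$ and a subgaussian distribution $\nu$ on $\RR$ with mean $0$ and variance $1$, called the prior. Let $\PP_{\lambda,\nu}$ be the law of
\[ Y=\lambda\,\hat x\hat x^\top+Z . \]
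Here $x\in\RR^n$ has i.i.d.\ entries from $\nu$, and $\hat x=x/|x|$, with $\hat x=0$ if $x=0$. The matrix $Z$ is symmetric and independent of $x$, with independent entries $Z_{ij}\sim\cN(0,1/n)$ for $i<j$ and $Z_{ii}\sim\cN(0,2/n)$. We test $\PP_0$, the law of $Z$, against $\PP_{\lambda,\nu}$ as $n\to\infty$.
\end{definition}

For $\lambda>1$ the top eigenvalue achieves \emph{strong detection}, meaning that both error probabilities vanish~\cite{FP07}. For $\lambda<1$ the best known efficient test thresholds the \emph{linear spectral statistic (LSS)} $-\sum_i\log(1-\lambda\mu_i+\lambda^2)$, where $\mu_i$ are the eigenvalues of $Y$~\cite{CL22}. At size $\alpha$ its limiting power is
\begin{equation}\label{eq:phi}
\phi_\lambda(\alpha)=1-\Phi\Big[\Phi^{-1}(1-\alpha)-\sqrt{-\tfrac12\log(1-\lambda^2)}\Big],
\end{equation}
where $\Phi$ is the standard normal distribution function. No test does better when $\nu$ is the Rademacher distribution $\Rad$~\cite{ALR87,EKJ20}. For sufficiently sparse priors, on the other hand, exhaustive search achieves strong detection at values $\lambda<1$~\cite{BMV18,PWBM18}. The question is whether a test of low complexity can beat $\phi_\lambda$ for such priors.

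\subsection{Average-case complexity}

Two conditional answers are known. Moitra and Wein~\cite{MW25} proved that LSS is optimal among tests of runtime $\exp(O(n^{1-\epsilon}))$, assuming a strengthening of the low-degree conjecture of~\cite{Hop18}. For finitely supported priors, Nagda and Wein~\cite{NW26} weakened the assumption to the hardness of strong detection for all $\lambda<1$. Both papers raise the problem of an unconditional result for \emph{polynomial threshold functions (PTFs)}, that is, tests $\One\{p>0\}$ with $p$ a polynomial. The problem has gained weight now that general forms of the low-degree conjecture are known to be false~\cite{Mao26}.

Lower bounds against PTF tests are recent. Diakonikolas, Kane, Liu and Pittas~\cite{DKLP25} proved them for non-Gaussian component analysis (see also~\cite{WLH26}). Yu~\cite{Yu26} treated symmetric PTFs of logarithmic degree for noisy random lifts. Hsieh et al.~\cite{HKK26} asked which tests are ruled out by a low-degree bound alone. After adding noise to the alternative, they ruled out tests based on symmetric polynomials of a Gaussian vector, of degree $O(\log n/\log\log n)$, or on a subgraph count of constant size. Chen and Li~\cite{ChL26} did the same for all tests based on eigenvalues. The bibliography of~\cite{WLH26} also lists a work entitled \emph{PTF lower bounds from low-degree testing lower bounds in additive noise models}. We have not been able to consult it, and it may overlap with the consequences of our results for additive models.

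A closely related question in pseudorandomness asks how many moments of the Gaussian a distribution must match in order to fool PTFs of degree $D$. Following work on $D=1,2$~\cite{DGJSV10,DKN10}, Kane~\cite{Kan11a} showed that $O_D(\epsilon^{-2^{O(D)}})$ moments suffice for error $\epsilon$. The dimension-free bounds on the degree of sandwiching polynomials are likewise doubly exponential in $D$ or worse~\cite{STW24,KSV26}. The generators of~\cite{OST20,KM22} have polynomial dependence on $D$, but they are sums of many independent moment-matching vectors, and a planted distribution need not have that form.

\subsection{Our contributions}

Say that a polynomial $p$ has \emph{precision} $M$ if, under the null, $|p|$ is at least $e^{-M}$ times its root mean square with probability $1-o(1)$. Every polynomial of degree $D$ has precision $O(D\log(Dn))$.

\begin{theorem}[Main result, informal]\label{thm:informal}
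In the spiked Wigner testing problem with any $\lambda<1$ and any prior, no PTF of degree $D$ and precision $M$ with $MD\le n^{1-\epsilon}$ has a better asymptotic error tradeoff than LSS. In particular, no PTF of degree at most $n^{1/2-\epsilon}$ does.
\end{theorem}

The formal statement is Theorem~\ref{thm:main}. A PTF of degree $O(\log n)$ attains $\phi_\lambda$, so this curve is exactly the optimal one for the class. The exponent in $MD\le n^{1-\epsilon}$ cannot be raised above $1$, since for sparse priors a PTF with $M=1$ and $D=O(n)$ achieves strong detection. The results of~\cite{MW25,NW26} apply to all fast algorithms but need a hardness assumption. Ours applies to a restricted class and needs none.

Theorem~\ref{thm:informal} comes from a statement about arbitrary alternatives.

\begin{theorem}[General Gaussian null, informal]
If the degree-$K$ likelihood ratio is bounded in $L^2$, then it determines the asymptotic power of every PTF of degree at most $K^{1/3-\epsilon}$. If it is bounded in $L^b$ for every finite $b$, the same holds up to degree $K^{1/2-\epsilon}$. The exponent $1/2$ is optimal.
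\end{theorem}

This is Theorem~\ref{thm:transfer}. It requires no added noise, symmetry or additive structure. It yields a Neyman--Pearson lemma for PTFs (Corollary~\ref{cor:np}). The approximation theorem behind it also shows that matching $(D/\epsilon)^{2+o(1)}$ Gaussian moments fools all PTFs of degree $D$ (Corollary~\ref{cor:fool}).

We do not settle the case of degree between $\sqrt n$ and $n$ with no assumption on precision. Section~\ref{sec:discussion} explains why a bound on the low-degree likelihood ratio is not enough there.

\subsection*{Notation}

We write $\cQ$ for the standard Gaussian measure on $\RR^N$, and $\|f\|_s$ and $\langle f,g\rangle$ for the norms and inner product under $\cQ$. The symbol $|\cdot|$ denotes the Euclidean (Frobenius) norm of a vector or tensor, and $\nabla^j$ is the tensor of derivatives of order $j$. The space of real polynomials of degree at most $K$ is $\Pol_K$. Constants $C,c>0$ may change between occurrences and may depend on parameters declared fixed, but never on the dimension.

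\section{Main Results}

\subsection{Background}

\subsubsection{ROC curve}

A sequence of tests \emph{asymptotically achieves} $(\alpha,\beta)$ if it rejects with probability at most $\alpha+o(1)$ under the null and at least $\beta-o(1)$ under the alternative. The \emph{ROC curve} of a class of tests assigns to each $\alpha$ the supremum of the achievable $\beta$.

\subsubsection{Low-degree likelihood ratio}

Let $\cP$ be a distribution on $\RR^N$ with finite moments up to order $K$. Its \emph{degree-$K$ likelihood ratio} is the unique $L^{\le K}\in\Pol_K$ with
\begin{equation}\label{eq:ldlr}
\EE_\cP[h]=\langle L^{\le K},h\rangle\qquad\text{for all }h\in\Pol_K .
\end{equation}
When $d\cP/d\cQ\in L^2(\cQ)$, this is its orthogonal projection onto $\Pol_K$. See~\cite{KWB19} for background.

\subsubsection{Precision of a polynomial test}

We absorb the threshold into the polynomial, so that the test rejects when $p>0$. We always assume $p\not\equiv0$ and $D\ge1$.

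\begin{definition}
A sequence of polynomials $p=p_n$ has \emph{precision} $M=M_n\ge1$ if
\[ \cQ\big(|p|<e^{-M}\|p\|_2\big)=o(1). \]
\end{definition}

By Chebyshev's inequality, perturbing such a polynomial by $o(e^{-M})\|p\|_2$ in $L^2$ changes its sign with probability $o(1)$ under $\cQ$. Thus $M$ counts the digits of $p$ that matter. A polynomial that strongly separates the two hypotheses, in the usual sense that the gap between its means dominates its standard deviations, has precision $1$ once the midpoint of the means is subtracted.

The Carbery--Wright inequality~\cite{CW01} states that $\cQ(|p|\le\tau\|p\|_2)\le CD\tau^{1/D}$ for all $p\in\Pol_D$ and $\tau>0$. Therefore, for an absolute constant $C\ge e$,
\begin{equation}\label{eq:cw}
\cQ\big(|p|<e^{-M}\|p\|_2\big)\le\epsilon\qquad\text{when }M=D\log(CD/\epsilon).
\end{equation}

\subsection{Our Approach: General Gaussian Null}

A test can be compared with~\eqref{eq:ldlr} once it is enclosed between two polynomials. This use of sandwiching polynomials is standard in pseudorandomness~\cite{Baz09}. Our main technical result supplies such polynomials of low degree.

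\begin{theorem}[Sandwiching]\label{thm:sandwich}
Fix $a\in[1,2]$ and
\[ \kappa>\kappa_a:=\frac{\pi}{\arccos(1-1/a)} . \]
There is a constant $C$ such that the following holds for all $N,D,M\ge1$ and $\epsilon\in(0,1/2]$. If $p\in\Pol_D$ satisfies $\cQ(|p|<e^{-M}\|p\|_2)\le\epsilon$, then there are polynomials $f_-,f_+$ of degree at most $C(\sqrt{MD}/\epsilon)^\kappa$ with
\[ f_-\le\One\{p>0\}\le f_+\quad\text{on all of }\RR^N,\qquad \|f_+-f_-\|_a\le C\epsilon^{1/a}. \]
\end{theorem}

Note that $\kappa_1=2$ and $\kappa_2=3$. The proof occupies Section~\ref{sec:proofs}. Taking $a=1$ and $M$ as in~\eqref{eq:cw} gives the following.

\begin{corollary}\label{cor:fool}
Fix $\delta>0$. If $\cP$ has the same moments as $\cQ$ up to order $C_\delta(D/\epsilon)^{2+\delta}$, then $|\cP(p>0)-\cQ(p>0)|\le\epsilon$ for every $p\in\Pol_D$.
\end{corollary}

For testing we need the version in which the moments do not match exactly.

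\begin{theorem}[Power of a PTF]\label{thm:transfer}
Fix $b\in[2,\infty]$ and $0<\chi<\frac2\pi\arccos(1/b)$. Let $\cP=\cP_n$ and $K=K_n\to\infty$ satisfy $\|L^{\le K}\|_b=O(1)$. Suppose that $p=p_n$ either has degree at most $K^{\chi/2}$, or has degree at most $D$ and precision $M$ with $MD\le K^\chi$. Then
\begin{equation}\label{eq:transfer}
\cP(p>0)=\big\langle L^{\le K},\One\{p>0\}\big\rangle+o(1).
\end{equation}
\end{theorem}

\begin{proof}
The first case reduces to the second with a slightly larger $\chi$, by~\eqref{eq:cw} with $\epsilon=1/K$. In the second case, let $a$ be the exponent conjugate to $b$. Then $1-1/a=1/b$, so we can fix $\kappa\in(\kappa_a,2/\chi)$. Apply Theorem~\ref{thm:sandwich} with
\[ \epsilon=\max\big\{1/\log K,\ \cQ(|p|<e^{-M}\|p\|_2)\big\}=o(1). \]
The polynomials $f_\pm$ have degree at most $C(K^{\chi/2}\log K)^\kappa$, which is at most $K$ for large $n$. With $f=\One\{p>0\}$, equation~\eqref{eq:ldlr} and H\"older's inequality give
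\[ \EE_\cP[f]\le\langle L^{\le K},f_+\rangle\le\langle L^{\le K},f\rangle+\|L^{\le K}\|_b\,\|f_+-f_-\|_a . \]
The last term is $o(1)$. The lower bound follows in the same way from $f_-$.
\end{proof}

For $b=2$ every $\chi<2/3$ is allowed, and we obtain PTF versions of the basic facts about likelihood ratios.

\begin{corollary}\label{cor:np}
Fix $\epsilon>0$. Suppose $K\to\infty$ and $\|L^{\le K}\|_2=O(1)$, and let $p$ have degree at most $K^{1/3-\epsilon}$.
\begin{enumerate}
\item The test $\One\{p>0\}$ does not achieve strong detection.
\item If $\|L^{\le K}\|_2=1+o(1)$, then $\cP(p>0)-\cQ(p>0)=o(1)$.
\item (Neyman--Pearson for PTFs.) Suppose that $\|L^{\le K}-L^{\le d}\|_2=o(1)$ for some $d\le K^{1/3-\epsilon}$. If the test $\One\{L^{\le d}>\theta\}$ has the same size as $\One\{p>0\}$, then
\[ \cP(p>0)\le\cP(L^{\le d}>\theta)+o(1). \]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $f=\One\{p>0\}$. By~\eqref{eq:transfer} and Cauchy--Schwarz, $\EE_\cP f\le\|L^{\le K}\|_2\sqrt{\EE_\cQ f}+o(1)$, which gives (1). For (2), use $\|L^{\le K}-1\|_2^2=\|L^{\le K}\|_2^2-1$. For (3), let $f^*=\One\{L^{\le d}>\theta\}$. Applying~\eqref{eq:transfer} to both tests and using that their sizes agree,
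\[ \EE_\cP[f^*-f]=\langle L^{\le d}-\theta,\,f^*-f\rangle+o(1). \]
The integrand on the right is nonnegative everywhere.
\end{proof}

\begin{remark}[Additive models]
Let $\cP_\lambda$ be the law of $\lambda X$ plus independent standard Gaussian noise. The degree-$j$ Hermite component of $L_\lambda^{\le K}$ is proportional to $\lambda^j$. So if $\|L_{\lambda'}^{\le K}\|_2=O(1)$ with $\lambda'/\lambda>1$ fixed, the hypothesis of (3) holds at $\lambda$ for every $d\to\infty$ in the allowed range. In this setting, thresholding the low-degree likelihood ratio is therefore optimal among PTFs. Whether this is so was asked in~\cite{MW25,NW26}.
\end{remark}

\subsection{Our Approach: Spiked Wigner Model}

We identify $\PP_0$ with $\cQ$ through the coordinates $\sqrt n\,Y_{ij}$ for $i<j$ and $\sqrt{n/2}\,Y_{ii}$. Write $L_\nu^{\le K}$ for the degree-$K$ likelihood ratio of $\PP_{\lambda,\nu}$. The plan is to show that a PTF cannot tell the prior $\nu$ from the Rademacher prior, for which the problem is solved.

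\subsubsection{Step 1: The Rademacher benchmark}

\begin{fact}\label{fact:known}
Fix $\lambda\in(0,1)$ and a prior $\nu$.
\begin{enumerate}
\item \textup{(\cite{ALR87,EKJ20}; see also~\cite{MW25}.)} Against $\PP_{\lambda,\Rad}$, no sequence of tests asymptotically achieves a point with $\beta>\phi_\lambda(\alpha)$.
\item \textup{(\cite{CL22} and~\cite[Appendix A]{MW25}.)} Against $\PP_{\lambda,\nu}$, each point $(\alpha,\phi_\lambda(\alpha))$ with $0<\alpha<1$ is asymptotically achieved by thresholding $\Tr h(Y)$, where $h$ is a polynomial of degree $O(\log n)$.
\item \textup{(\cite{MW25}.)} If $K\to\infty$ and $K=o(n/\log n)$, then $\|L_\nu^{\le K}\|_2^2\to(1-\lambda^2)^{-1/2}$.
\end{enumerate}
\end{fact}

\subsubsection{Step 2: Higher moments of $L^{\le K}$}

\begin{proposition}\label{prop:moments}
Fix $\lambda\in(0,1)$ and a prior $\nu$, and let $K\to\infty$ with $K=o(n/\log n)$. Then $\|L_\nu^{\le K}\|_b=O(1)$ for every fixed even integer $b$, and $\|L_\nu^{\le K}-L_\Rad^{\le K}\|_2=o(1)$.
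\end{proposition}

The proof, given in Appendix~\ref{app:moments}, extends the second moment calculation of~\cite{MW25} to $b$ independent copies of the spike.

\subsubsection{Step 3: Conclusion}

\begin{theorem}\label{thm:main}
Fix $\lambda\in(0,1)$, $\epsilon\in(0,1/2)$ and a prior $\nu$. Let $p=p_n$ be polynomials in the entries of $Y$ such that either
\begin{enumerate}
\item $p$ has degree at most $n^{1/2-\epsilon}$, or
\item $p$ has degree at most $D$ and precision $M$, with $MD\le n^{1-\epsilon}$.
\end{enumerate}
Then
\begin{equation}\label{eq:universal}
\PP_{\lambda,\nu}(p>0)-\PP_{\lambda,\Rad}(p>0)\to0 .
\end{equation}
Consequently the tests $\One\{p>0\}$ do not asymptotically achieve any $(\alpha,\beta)$ with $\beta>\phi_\lambda(\alpha)$, and $\phi_\lambda$ is the ROC curve of this class.
\end{theorem}

\begin{proof}
Let $K=\lfloor n/\log^2n\rfloor$. Fix $\chi\in(1-\epsilon,1)$ and an even $b$ with $\frac2\pi\arccos(1/b)>\chi$. For large $n$ we have $n^{1-\epsilon}\le K^\chi$ and $n^{1/2-\epsilon}\le K^{\chi/2}$. By Proposition~\ref{prop:moments}, Theorem~\ref{thm:transfer} applies to both priors. The difference in~\eqref{eq:universal} is therefore at most $\|L_\nu^{\le K}-L_\Rad^{\le K}\|_2+o(1)=o(1)$ in absolute value. The last sentence follows from Fact~\ref{fact:known}(1) and (2).
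\end{proof}

\begin{remark}[Combining tests]
The conclusion extends to any function of the signs of a fixed number of polynomials of degree at most $n^{1/2-\epsilon}$. Such a function is a linear combination of products of signs, and a product of signs is almost everywhere the sign of the product. By~\eqref{eq:transfer} and Fact~\ref{fact:known}(3), any such function $f$ with values in a fixed interval $[1/B,B]$ satisfies
\[ \EE_{\PP_{\lambda,\nu}}[f]\big/\|f\|_2\le(1-\lambda^2)^{-1/4}+o(1). \]
This is the inequality that~\cite{MW25} conjectures for efficiently computable $f$.
\end{remark}

\subsection{Discussion}\label{sec:discussion}

Two elementary examples show where our results are sharp. Both are folklore in spirit, and Appendix~\ref{app:sharp} verifies them.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item For every $\lambda\in(0,1)$ there is a prior for which a PTF of degree $O(n)$ and precision $1$ achieves strong detection in the spiked Wigner model.
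\item For all $K\ge2$ and $R\ge2$ there are a distribution $\cP$ on $\RR$ with $L^{\le K}=1$ and a polynomial $p$ of degree $O(R\sqrt K)$ such that $\cP(p>0)\ge1-R^{-2}$ and $\cQ(p>0)\le R^{-2}$.
\end{enumerate}
\end{proposition}

Part (1) shows that the exponent in Theorem~\ref{thm:main}(2) is optimal. Part (2) shows the same for the exponent of $D$ in Corollary~\ref{cor:fool}, and for Theorem~\ref{thm:transfer} as $b\to\infty$.

We expect Theorem~\ref{thm:main} to hold for every PTF of degree at most $n^{1-\epsilon}$, but we have not proved this. By part (2), a proof would have to use more about the model than a bound on $L^{\le K}$ for $K=O(n)$. The natural extra input is the Gaussian noise in the alternative, which our argument uses only to compute $L^{\le K}$.

We also do not know whether the exponent $1/3$ in Corollary~\ref{cor:np} can be raised to $1/2$. The loss occurs in Lemma~\ref{lem:tail}, a weighted Gaussian relative of the heat-smoothing estimates of Mendel and Naor~\cite{MN14}.

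\subsection{Proof Overview}

The difficulty with PTFs is one of scale. A polynomial of degree $D$ can be $e^{-\Omega(D)}$ times smaller on typical inputs than its $L^2$ norm, so the moments of $p$ may describe only rare events. We remove this effect by dividing $p$ by a local scale, in three steps.

First we build a positive polynomial $q\ge p^2$ from $p$ and its derivatives. It satisfies $|\nabla\log q|\le2\Gamma$ everywhere, and for $\Gamma$ somewhat larger than $\sqrt{MD}$ it is close to $p^2$ on most inputs. The idea that the derivatives of a polynomial are typically controlled by its value is due to Kane~\cite{Kan11b} and was developed in~\cite{OST20,KM22,DKLP25}. We obtain the rate $\sqrt{MD}$ by counting zeros along a random complex curve.

Second, we show that any such slowly varying polynomial has an approximate inverse: a polynomial $r$ of degree about $\Gamma^2$ with $qr\approx1$. The point is that $(1-qr)^2$ is again a nonnegative polynomial with small mean. It certifies that $r\approx1/q$ under any distribution with the right low moments.

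Third, $p/\sqrt q$ is close to the sign of $p$, and it is an integral of the rational functions $p/(q+\rho^2)$. Replacing each denominator by its approximate inverse gives the sandwich. Rational approximation of the sign function has a long history in the study of PTFs; see~\cite{BRS95}.

\section{Proofs}\label{sec:proofs}

This section proves Theorem~\ref{thm:sandwich}. Throughout, $y$ and $g$ are independent samples from $\cQ$, and
\[ y_z=y\cos z+g\sin z,\qquad g_z=-y\sin z+g\cos z . \]
For real $z$ the pair $(y_z,g_z)$ has the same law as $(y,g)$, and $\frac{d}{dz}y_z=g_z$.

\subsection{A slowly varying majorant}

\begin{lemma}\label{lem:flat}
Let $M\ge1$, and let $H:\RR^N\to\RR^m$ be a polynomial map of degree at most $D$ with $|H|\ge e^{-M}$ everywhere and $\EE_\cQ|H|^2\le3$. Then for all $T>0$,
\[ \cQ\big(|\nabla H|>T|H|\big)\le\frac{C\sqrt{MD}}{T}\,\log\big(e+T\sqrt M\big). \]
\end{lemma}

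\begin{proof}
Let $\xi\in\RR^m$ be an independent standard Gaussian vector, and consider the random entire function $h(z)=\xi\cdot H(y_z)$. Its law is invariant under real translations of $z$.

\emph{Reduction to $h$.} Given $y$, the variable $h'(0)=\xi^\top\nabla H(y)\,g$ has second moment $|\nabla H|^2$ and fourth moment at most $9|\nabla H|^4$. By the Paley--Zygmund inequality, $|h'(0)|\ge|\nabla H|/2$ with probability at least $1/16$. Also $h(0)\sim\cN(0,|H|^2)$, so $|h(0)|>3|H|$ with probability less than $0.003$. Hence
\begin{equation}\label{eq:reduce}
\cQ(|\nabla H|>T|H|)\le20\Pr\big(|h'(0)/h(0)|>T/6\big).
\end{equation}

\emph{Growth.} The Hermite generating function $G_v(y)=\exp(v\cdot y-|v|^2/2)$, $v\in\RR^N$, satisfies
\[ \EE\big[G_v(y_z)\overline{G_{v'}(y_z)}\big]=\exp\big((|\cos z|^2+|\sin z|^2)\,v\cdot v'\big), \]
and $|\cos z|^2+|\sin z|^2=\cosh(2\Im z)\le e^{2|z|^2}$. So substituting $y_z$ keeps the Hermite components of $H$ orthogonal and multiplies the squared norm of the $j$th by $\cosh^j(2\Im z)$. Thus $\EE|h(z)|^2\le3e^{2D|z|^2}$, and by concavity
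\[ \EE\log^+|h(z)|\le\tfrac12\log\big(1+3e^{2D|z|^2}\big)\le1+D|z|^2 . \]
Since $|H|\ge e^{-M}$, we also have $\EE\log^+(1/|h(0)|)\le M+1$. Let $B(r)$ be the average of $\log^+|h(z)/h(0)|$ over the circle $|z|=r$, and set $R=\sqrt{M/D}$. Then $\EE B(r)\le19M$ for $r\le4R$.

\emph{Zeros.} Let $z_j$ be the zeros of $h$, and let $\mathsf n(r)$ count those with $|z_j|<r$. Jensen's formula gives $\mathsf n(2R)\log2\le B(4R)$. For $r\le R$, the disc of radius $2R$ contains at least $R/r$ disjoint real translates of the disc of radius $r$. By translation invariance,
\begin{equation}\label{eq:zeros}
\EE\,\mathsf n(r)\le CMr/R=C\sqrt{MD}\;r\qquad(0<r\le R).
\end{equation}

\emph{The logarithmic derivative.} Differentiating the Poisson--Jensen formula at the origin gives
\[ \frac{h'(0)}{h(0)}=\frac1{\pi R}\int_0^{2\pi}\log\Big|\frac{h(Re^{i\omega})}{h(0)}\Big|\,e^{-i\omega}\,d\omega-\sum_{|z_j|<R}\Big(\frac1{z_j}-\frac{\bar z_j}{R^2}\Big). \]
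The logarithm in the integral has nonnegative average, so the average of its absolute value is at most $2B(R)$. Therefore
\[ |h'(0)/h(0)|\le4B(R)/R+\sum_{|z_j|<R}1/|z_j| . \]
Let $r_0=\min\{R,1/T\}$. By~\eqref{eq:zeros}, $\mathsf n(r_0)=0$ except with probability $C\sqrt{MD}/T$. When $\mathsf n(r_0)=0$, the right side above equals
\[ \frac{4B(R)+\mathsf n(R)}{R}+\int_{r_0}^R\frac{\mathsf n(r)}{r^2}\,dr . \]
This expression has mean at most $C\sqrt{MD}\,(1+\log(R/r_0))$. Markov's inequality, \eqref{eq:reduce} and $R\le\sqrt M$ complete the proof.
\end{proof}

\begin{proposition}\label{prop:majorant}
Let $p\in\Pol_D$ satisfy $\|p\|_2=1$ and $\cQ(|p|<e^{-M})\le\epsilon$, where $M\ge1$. Let $\Gamma\ge2\sqrt{MD}$ and $\tau=e^{-M}/\Gamma$, and define
\[ q=\tau^2+\sum_{k=0}^D\Gamma^{-2k}|\nabla^kp|^2 . \]
Then $q\in\Pol_{2D}$, $|\nabla^jq|\le(2\Gamma)^jq$ everywhere for all $j\ge1$, and
\[ \EE_\cQ\Big[1-\frac{p^2}{q}\Big]\le\epsilon+\frac{C\sqrt{MD}\,\log^2\Gamma}{\Gamma}. \]
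\end{proposition}

\begin{proof}
Write $q=|H|^2$ with $H=(\tau,p,\Gamma^{-1}\nabla p,\dots,\Gamma^{-D}\nabla^Dp)$. Differentiation shifts the blocks of $H$ by one place, so
\begin{equation}\label{eq:shift}
|\nabla H|^2=\Gamma^2(q-p^2-\tau^2),\qquad|\nabla^jH|\le\Gamma^j|H| .
\end{equation}
The Leibniz rule gives $|\nabla^jq|\le\sum_i\binom ji|\nabla^iH|\,|\nabla^{j-i}H|\le(2\Gamma)^jq$.

The Hermite expansion shows that $\EE|\nabla^kp|^2\le D^k$. Hence $\EE|H|^2\le1+\sum_k4^{-k}\le3$, and Lemma~\ref{lem:flat} applies with $M+\log\Gamma\le3M\log\Gamma$ in place of $M$. The ratio $X=|\nabla H|/|H|$ is at most $\Gamma$, so
\[ \EE X^2=\int_0^\Gamma2T\,\cQ(X>T)\,dT\le C\,\Gamma\sqrt{MD}\,\log^2\Gamma . \]
By~\eqref{eq:shift}, $1-p^2/q=\tau^2/q+X^2/\Gamma^2$. Finally, $\tau^2/q$ is always at most $1$, and it is at most $\Gamma^{-2}$ when $|p|\ge e^{-M}$.
\end{proof}

\subsection{Approximate inverses}

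\begin{proposition}\label{prop:inverse}
Fix $s\ge2$ and $\kappa>\pi/\arccos(1-2/s)$. Let $\Gamma\ge2$, and let $W$ be a polynomial with $\inf W>0$ and $|\nabla^jW|\le(2\Gamma)^jW$ everywhere for all $j\ge1$. Then there is a polynomial $r$ of degree at most $\Gamma^\kappa+1$ with
\[ \|1-Wr\|_s\le C\,\Gamma^{-3}. \]
The constant depends only on $s$ and $\kappa$.
\end{proposition}

Fix $\theta$ with $\pi/\kappa<\theta<\arccos(1-2/s)$, and put $\gamma=\pi/(2\theta)$. Then $\theta<\pi/2$ and $2\gamma<\kappa$.

Let $\mathcal L=\Delta-y\cdot\nabla$, and let $U_t=e^{t\mathcal L}$ be the Ornstein--Uhlenbeck semigroup. Thus $U_t\varphi(y)=\EE_g\,\varphi(y_\omega)$ when $\cos\omega=e^{-t}$, and $\nabla U_t=e^{-t}U_t\nabla$. On polynomials, $U_z$ is defined for complex $z$ by multiplying the $j$th Hermite component by $e^{-jz}$.

We approximate $1/W$ first by smoothed versions of itself, and then those by polynomials. The first lemma combines Davies' method of exponential weights~\cite{Dav89} with the standard proof that Markov semigroups are analytic on $L^s$~\cite{LP95}.

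\begin{lemma}\label{lem:sector}
For every polynomial $\varphi$ and every $z$ with $|\arg z|\le\theta$,
\[ \|W\,U_z\varphi\|_s\le e^{C\Gamma^2|z|}\,\|W\varphi\|_s . \]
\end{lemma}

\begin{proof}
Fix $|\vartheta|\le\theta$. For $x\ge0$ let $u=U_{xe^{i\vartheta}}\varphi$ and $F(x)=\EE[W^s|u|^s]$. Gaussian integration by parts gives
\[ F'(x)=s\Re e^{i\vartheta}\,\EE\big[W^s|u|^{s-2}\bar u\,\mathcal Lu\big]=-s\Re e^{i\vartheta}\,\EE\big[\nabla u\cdot\nabla(W^s|u|^{s-2}\bar u)\big], \]
where the dot product is bilinear. At points where $u\ne0$, write $(\bar u/|u|)\nabla u=A+iB$ with real vectors $A,B$. Then
\[ \Re e^{i\vartheta}\,\nabla u\cdot\nabla(|u|^{s-2}\bar u)=|u|^{s-2}\Big[\cos\vartheta\,\big((s-1)|A|^2+|B|^2\big)-(s-2)\sin\vartheta\;A\cdot B\Big]. \]
The condition $\cos\theta>1-2/s$ is equivalent to $(s-2)\tan\theta<2\sqrt{s-1}$. So the quadratic form in brackets is positive definite, uniformly in $\vartheta$, and the left side is at least $c|u|^{s-2}|\nabla u|^2$. This bound also holds where $u=0$. Since $|\nabla W^s|\le2s\Gamma W^s$,
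\[ F'(x)\le s\,\EE\big[W^s|u|^{s-2}\big(-c|\nabla u|^2+2s\Gamma|u||\nabla u|\big)\big]\le\frac{s^3\Gamma^2}{c}F(x). \]
Integrating this inequality proves the lemma.
\end{proof}

The measure $W^s\,d\cQ$ has finite exponential moments, so polynomials are dense in $L^s(W^sd\cQ)$. This space embeds continuously in $L^s(\cQ)$ because $\inf W>0$. For real $z\ge0$, Lemma~\ref{lem:sector} therefore extends to all $\varphi$ with $W\varphi\in L^s$.

The next lemma uses duality and the maximum principle, as in the work of Eskenazis and Ivanisvili~\cite{EI20} on the Hamming cube.

\begin{lemma}\label{lem:tail}
For $0<t\le1$, every integer $K\ge0$, and every real $\varphi$ with $W\varphi\in L^s$,
\[ \inf_{r\in\Pol_K}\|W(U_t\varphi-r)\|_s\le\exp\big(C\Gamma^2t-cKt^\gamma\big)\,\|W\varphi\|_s . \]
\end{lemma}

\begin{proof}
By density we may assume that $\varphi$ is a polynomial with $\|W\varphi\|_s=1$. Let $s'$ be the conjugate exponent. By the Hahn--Banach theorem, it suffices to bound $\langle\psi,U_t\varphi\rangle$ when $\|\psi/W\|_{s'}\le1$ and $\psi$ is orthogonal to $\Pol_K$.

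The function $\Psi(z)=\langle\psi,U_z\varphi\rangle$ is a polynomial in $e^{-z}$ with no terms of degree $K$ or less. By Lemma~\ref{lem:sector},
\[ |\Psi(z)|\le e^{A\Re z}\quad\text{for }|\arg z|\le\theta,\qquad\text{where }A=C\Gamma^2/\cos\theta . \]
Let $x_0=\pi/\tan\theta$. On the line $\Re z=x_0$, the sector contains a full period of $\Psi$. So $|\Psi|\le e^{Ax_0}$ on the whole line, and the Schwarz lemma in the variable $e^{-z}$ gives $|\Psi|\le e^{Ax_0-K}$ on the line $\Re z=x_0+1$.

Set $c=(\cos\theta/(x_0+1))^\gamma$, and consider $\Psi(z)\exp(-Az+cKz^\gamma)$ on the triangle $\{|\arg z|\le\theta,\ \Re z\le x_0+1\}$. On the two slanted sides $\Re z^\gamma=0$, and on the vertical side $c|z|^\gamma\le1$. Hence the function has modulus at most $1$ on the boundary. The maximum principle at $z=t$ gives $|\Psi(t)|\le\exp(At-cKt^\gamma)$.
\end{proof}

The error made by smoothing is controlled by the rotation argument of Maurey and Pisier~\cite{Pis86}.

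\begin{lemma}\label{lem:smooth}
Let $0<t\le\Gamma^{-2}$ and $\sigma\ge2$. Let $\varphi$ be a smooth function, possibly tensor-valued, that is bounded together with all its derivatives. Then
\[ \|W(\varphi-U_t\varphi)\|_\sigma\le C_\sigma\sqrt t\,\|W\nabla\varphi\|_{2\sigma}. \]
\end{lemma}

\begin{proof}
Let $\omega=\arccos e^{-t}\le C\sqrt t$. Then $U_t\varphi(y)-\varphi(y)=\EE_g\int_0^\omega\nabla\varphi(y_x)\,g_x\,dx$. By the inequalities of Jensen, Minkowski and H\"older, with norms taken over $(y,g)$,
\[ \|W(\varphi-U_t\varphi)\|_\sigma\le\int_0^\omega\Big\|\frac{W(y)}{W(y_x)}\Big\|_{2\sigma}\,\big\|W(y_x)\nabla\varphi(y_x)\,g_x\big\|_{2\sigma}\,dx . \]
Since $g_x$ is a standard Gaussian independent of $y_x$, the second factor is at most $C_\sigma\|W\nabla\varphi\|_{2\sigma}$. For the first, write $\log(W(y)/W(y_x))=-\int_0^x\nabla\log W(y_v)\cdot g_v\,dv$. Jensen's inequality and $|\nabla\log W|\le2\Gamma$ give
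\[ \EE\Big(\frac{W(y)}{W(y_x)}\Big)^{2\sigma}\le\frac1x\int_0^x\EE\exp\big(-2\sigma x\,\nabla\log W(y_v)\cdot g_v\big)\,dv\le e^{8\sigma^2x^2\Gamma^2}\le C_\sigma . \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Fix $\delta>0$ with $(2+2\delta)\gamma+\delta\le\kappa$. Set
\[ t=\Gamma^{-2-2\delta},\qquad k=\lceil3/\delta\rceil,\qquad K=\lceil\Gamma^\kappa\rceil,\qquad\varphi=1/W . \]
Differentiating $W\varphi=1$ gives
\[ W|\nabla^j\varphi|\le\sum_{i=1}^j\binom ji(2\Gamma)^i\,W|\nabla^{j-i}\varphi| . \]
By induction, $W|\nabla^j\varphi|\le C_j\Gamma^j$ everywhere. In particular $\varphi$ and its derivatives are bounded.

Define $T_0=I$ and $T_j=\prod_{i=0}^{j-1}(I-e^{it}U_t)$, where $i$ is an integer index. Then $T_j\varphi=(I-U_t)\psi$ with $\psi=\prod_{i=1}^{j-1}(I-e^{it}U_t)\varphi$. The relation $\nabla U_t=e^{-t}U_t\nabla$ gives $\nabla\psi=T_{j-1}\nabla\varphi$. So Lemma~\ref{lem:smooth} yields
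\[ \|WT_j\varphi\|_\sigma\le C_\sigma\sqrt t\,\|WT_{j-1}\nabla\varphi\|_{2\sigma}, \]
and the same holds with any $\nabla^l\varphi$ in place of $\varphi$. Applying this $k$ times,
\[ \|WT_k\varphi\|_s\le Ct^{k/2}\|W\nabla^k\varphi\|_{2^ks}\le C(\Gamma\sqrt t)^k\le C\Gamma^{-3}. \]

Expanding the product $T_k$ gives $\varphi=T_k\varphi+U_t\tilde\varphi$. Here $\tilde\varphi$ is a linear combination of $\varphi,U_t\varphi,\dots,U_{(k-1)t}\varphi$ with coefficients bounded in terms of $k$. Lemma~\ref{lem:sector} gives $\|W\tilde\varphi\|_s\le C$. Since $\Gamma^2t\le1$ and $Kt^\gamma\ge\Gamma^\delta$, Lemma~\ref{lem:tail} provides $r\in\Pol_K$ with
\[ \|W(U_t\tilde\varphi-r)\|_s\le Ce^{-c\Gamma^\delta}\le C\Gamma^{-3}. \]
The identity $1-Wr=WT_k\varphi+W(U_t\tilde\varphi-r)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sandwich}}

Normalize $\|p\|_2=1$. Fix $\kappa'\in(\kappa_a,\kappa)$ and set $\Gamma=(\sqrt{MD}/\epsilon)^{\kappa/\kappa'}$. Then $\Gamma\ge2\sqrt{MD}$, $\Gamma\ge1/\epsilon$, and $\sqrt{MD}\log^2\Gamma/\Gamma\le C\epsilon$. Take $q$ and $\tau$ from Proposition~\ref{prop:majorant}, and let $u=p/\sqrt q\in[-1,1]$. The function $S=2\cdot\One\{p>0\}-1$ satisfies
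\begin{equation}\label{eq:sign}
|S-u|=1-|u|\le1-u^2,\qquad\|1-u^2\|_a\le\big(\EE[1-u^2]\big)^{1/a}\le C\epsilon^{1/a}.
\end{equation}

\emph{Inverting the denominators.} For each $\rho\ge0$, the polynomial $W_\rho=q+\rho^2$ satisfies the hypotheses of Proposition~\ref{prop:inverse}. Apply it with $s=2a$ and exponent $\kappa'$. We obtain polynomials $r_\rho$ of degree at most $\Gamma^{\kappa'}+1$ such that $e_\rho=1-W_\rho r_\rho$ has $\|e_\rho\|_{2a}\le C\Gamma^{-3}$. For a fixed $r$, the norm $\|1-W_\rho r\|_{2a}$ is continuous in $\rho$. After doubling $C$, we may therefore take $r_\rho$ piecewise constant in $\rho$ on any compact interval. The polynomial
\[ E_\rho=\Gamma^{-3}+\Gamma^3e_\rho^2 \]
satisfies $|e_\rho|\le E_\rho$ everywhere and $\|E_\rho\|_a\le C\Gamma^{-3}$.

\emph{Approximating $u$.} We have $u=\frac2\pi\int_0^\infty p\,W_\rho^{-1}\,d\rho$. Let $\rho_0=\tau/\Gamma$ and $\rho_1=3^D\Gamma$, and define the polynomial
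\[ F=\frac2\pi\int_{\rho_0}^{\rho_1}p\,r_\rho\,d\rho . \]
The range $\rho<\rho_0$ contributes at most $\rho_0/\sqrt q\le1/\Gamma$ to $|u|$. The range $\rho>\rho_1$ contributes at most $|p|/\rho_1\le(1+p^2)/\rho_1$. In between, $|p|\rho\le W_\rho$, so
\[ |p\,W_\rho^{-1}-p\,r_\rho|=|p|\,|e_\rho|/W_\rho\le E_\rho/\rho . \]

\emph{Majorizing the error.} The bound $1-u^2$ in~\eqref{eq:sign} is not a polynomial, but
\begin{equation}\label{eq:r0}
1-u^2=(q-p^2)r_0+(1-u^2)e_0\le(q-p^2)r_0+E_0 .
\end{equation}
Combining these estimates, $|S-F|\le E$ on all of $\RR^N$, where $E$ is the polynomial
\[ E=(q-p^2)r_0+E_0+\frac1\Gamma+\frac{1+p^2}{\rho_1}+\int_{\rho_0}^{\rho_1}E_\rho\,\frac{d\rho}\rho . \]

We bound its terms in $L^a$. By~\eqref{eq:sign} and the identity in~\eqref{eq:r0}, the first has norm at most $C\epsilon^{1/a}+C\Gamma^{-3}$. Gaussian hypercontractivity gives $\|p^2\|_a\le\|p\|_4^2\le3^D$, so the fourth has norm at most $2/\Gamma$. Since $\log(\rho_1/\rho_0)=M+D\log3+3\log\Gamma\le C\Gamma^2$, the integral has norm at most $C/\Gamma$. Altogether $\|E\|_a\le C\epsilon^{1/a}$.

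The polynomials $f_\pm=(1+F\pm E)/2$ sandwich $\One\{p>0\}$, and $f_+-f_-=E$. Their degree is at most $2(\Gamma^{\kappa'}+1)+4D\le C(\sqrt{MD}/\epsilon)^\kappa$. \qed

\appendix

\section{Analysis of the Low-Degree Likelihood}\label{app:moments}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
In the standard Gaussian coordinates, $\PP_{\lambda,\nu}$ is a mixture of translates of $\cQ$ by vectors $v(x)$ with
\[ v(x)\cdot v(x')=\tfrac12\lambda^2n\,(\hat x\cdot\hat x')^2\ge0 . \]
The polynomial $L_\nu^{\le K}$ is the average over $x$ of the sum of the coefficients of $z^0,\dots,z^K$ in $G_{zv(x)}$, where $G_v(y)=\exp(v\cdot y-|v|^2/2)$.

Let $x^1,\dots,x^b$ be independent spikes. Put $A_{ij}=v(x^i)\cdot v(x^j)$ and $A=\sum_{i<j}A_{ij}$. Then
\[ \EE_\cQ\prod_{i=1}^bG_{z_iv(x^i)}=\exp\Big(\sum_{i<j}z_iz_jA_{ij}\Big). \]
All Taylor coefficients on the right are nonnegative, and $\EE_\cQ(L_\nu^{\le K})^b$ collects some of those of total degree at most $bK$. Writing $\exp^{\le m}$ for the Taylor polynomial of degree $m$, we get
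\begin{equation}\label{eq:replica}
\|L_\nu^{\le K}\|_b^b\le\EE\exp^{\le bK/2}(A).
\end{equation}

We next bound the tail of $A$. Fix $\eta\in(0,1)$ with $\zeta:=(1-\eta)^5/\lambda^2>1$. The vectors $X_l=(x^i_lx^j_l)_{i<j}$, $1\le l\le n$, are i.i.d.\ with mean zero and identity covariance. Their moment generating function is finite near the origin because $\nu$ is subgaussian. So there is $w_0>0$ such that $\EE e^{w\,\xi\cdot X_l}\le e^{(1+\eta)w^2/2}$ for all unit vectors $\xi$ and all $w\in[0,w_0]$. Choose a finite set of unit vectors with $\max_\xi\xi\cdot X\ge(1-\eta)|X|$ for all $X$. The Chernoff bound and a union bound over this set give
\[ \Pr\Big(\Big|\sum_lX_l\Big|\ge nw\Big)\le C\exp\big(-(1-\eta)^3nw^2/2\big)\qquad(0\le w\le w_0). \]
Except with probability $be^{-cn}$, every $|x^i|^2$ is at least $(1-\eta)n$, and then
\[ A\le\frac{\lambda^2\,|\sum_lX_l|^2}{2(1-\eta)^2n}. \]
Hence, for a small enough constant $\delta>0$,
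\[ \Pr(A\ge t)\le Ce^{-\zeta t}\qquad(0\le t\le\delta n). \]

Since $\zeta>1$, this gives $\EE[e^A\One\{A\le\delta n\}]=O(1)$. We always have $A\le b^2n$. With $m=bK/2=o(n/\log n)$, it follows that
\[ \EE\big[\exp^{\le m}(A)\One\{A>\delta n\}\big]\le(m+1)(b^2n)^m\,Ce^{-\zeta\delta n}=o(1). \]
By~\eqref{eq:replica}, $\|L_\nu^{\le K}\|_b=O(1)$.

For the second claim, draw $x$ from $\nu$ and $x'$ from $\Rad$ independently, and let $A'=v(x)\cdot v(x')\ge0$. The same generating function gives $\langle L_\nu^{\le K},L_\Rad^{\le K}\rangle=\EE\exp^{\le K}(A')$. By the central limit theorem and the law of large numbers, $A'$ converges in law to $\lambda^2\xi^2/2$ with $\xi\sim\cN(0,1)$. Apply Fatou's lemma to $\exp^{\le k}(A')$ for fixed $k$, and then let $k\to\infty$. This gives
\[ \liminf_{n\to\infty}\,\langle L_\nu^{\le K},L_\Rad^{\le K}\rangle\ge\EE e^{\lambda^2\xi^2/2}=(1-\lambda^2)^{-1/2}. \]
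Both squared norms converge to this value by Fact~\ref{fact:known}(3). Therefore $\|L_\nu^{\le K}-L_\Rad^{\le K}\|_2\to0$.
\end{proof}

\section{Examples Showing Sharpness}\label{app:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(1) Let $\nu$ take each of the values $\pm\rho^{-1/2}$ with probability $\rho/2$, and the value $0$ otherwise. Let $\mathcal X$ be the set of possible spikes with between $1$ and $2\rho n$ nonzero entries. The planted spike lies in $\mathcal X$ with probability $1-o(1)$, and $|\mathcal X|\le e^{hn}$ with $h\to0$ as $\rho\to0$.

Use the vectors $v(x)$ of Appendix~\ref{app:moments}, which have length $\ell=\lambda\sqrt{n/2}$. Let $k=\lfloor\lambda^2n/100\rfloor$ and
\[ \Sigma(y)=\sum_{x\in\mathcal X}\big(y\cdot v(x)/\ell\big)^{2k},\qquad T=(\ell/2)^{2k},\qquad p=\Sigma-T . \]
Under the alternative, the term of the planted spike exceeds $T$ with probability $1-o(1)$. Under the null,
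\[ \|\Sigma\|_2/T\le e^{hn}(4k)^k/T\le e^{hn}(0.32)^k, \]
which tends to $0$ if $\rho$ is small enough. So $p/T\to-1$ in $L^2(\cQ)$. Thus $p$ has precision $1$ and achieves strong detection.

(2) Let $\cP$ be the Gauss--Hermite quadrature measure with $K$ nodes. It matches the Gaussian moments up to order $2K-1$, so $L^{\le K}=1$. Its nodes are the zeros of a solution of $u''+(K+\frac12-x^2/4)u=0$. By Sturm comparison they are at least $\pi/\sqrt{K+1/2}$ apart, so $O(R\sqrt K)$ of them lie in $[-R,R]$. These nodes $x_j$ carry mass at least $1-R^{-2}$ by Chebyshev's inequality. The polynomial $p(x)=\delta-\prod_j(x-x_j)^2$ is positive at each of them, and $\cQ(p>0)\to0$ as $\delta\downarrow0$.
\end{proof}

\end{document}
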